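\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Crystals and quasicrystals in random rhombohedral tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider uniformly random tilings of $\R^d$ with $d+1$ rhombohedra, the analogue in dimension $d\ge3$ of random lozenge tilings. We prove that the height function has bounded variance whenever all tiles have positive frequency and four of the frequencies agree.

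As a consequence the tiling of maximal entropy is a crystal in every dimension $d\ge3$. For $d\ge4$ and irrational frequencies the tiling is a quasicrystal, with the Bragg peaks predicted by Elser and Henley. We also obtain localized states of the multinomial tiling model at every finite multiplicity.

The method applies to all convex height models with enough mirror symmetry. It shows that random graph homomorphisms and Lipschitz functions on $\Z^d$ are localized for $d\ge3$, and that the Ising model in dimension at least four has interface states at all temperatures below the critical one.
\end{abstract}

\section{Introduction}

A lozenge tiling of the plane is the projection of a stepped surface in $\R^3$. When the tiling is random this surface is rough: height differences have logarithmically growing variance \cite{KOS}. The random tiling theory of quasicrystals, due to Elser \cite{Elser} and Henley \cite{Henley}, predicts that above dimension two the corresponding surface fluctuates by only a bounded amount around a plane. If that plane is irrational, a tiling chosen at random, with no matching rules and no energy, should then diffract like a quasicrystal.

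There is good evidence for this picture. Several planar tilings have been treated by Bethe Ansatz \cite{Widom,Kalugin,dGN}, and rhombohedral tilings have been simulated \cite{LMN,WMDB}. Kenyon and Pohoata \cite{KP} introduced the \emph{multinomial tiling model}, in which each point is covered $N$ times, and found periodic and quasiperiodic covariances after letting $N\to\infty$. Nonperiodic order has also been proved at low temperature for specially constructed interactions on $\Z^4$ \cite{MT}. For uniformly random rhombohedral tilings themselves, the prediction has to our knowledge not been proved in any dimension.

This is a case of a general problem about random surfaces. Sheffield \cite[Section 10.2.2]{Sheffield} conjectured that height functions with convex interactions are \emph{localized} at all slopes when $d\ge3$. At zero slope this is known for various potentials which can be compared with a Gaussian one \cite{BLL,BFL,MP,Sellke}. These comparisons do not cover pure hard constraints, for which Peled \cite{Peled} proved localization on $\Z^d$ when $d$ is large. For tilted integer-valued surfaces, Adhikari, Gheissari and Peled \cite{AGP} recently proved localization at low temperature when two coordinates of the slope vanish.

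We prove localization here for all convex potentials, at all temperatures, provided the slope has the mirror symmetries of a regular tetrahedron.

Let $d\ge3$, let $e_0,\dots,e_d$ be the standard basis of $\R^{d+1}$, and let $\one$ be their sum. The vectors $v_i=e_i-\one/(d+1)$ generate a lattice $\Lambda$ in $\one^\perp\cong\R^d$. We make $\Lambda$ into a graph by joining $x$ to $x+v_i$ with an edge of \emph{type} $i$. A \emph{cell} is a closed path which takes each of the steps $v_0,\dots,v_d$ once. The convex hulls of the cells triangulate $\R^d$, and the $d!$ cells through a given edge make up a rhombohedron. A \emph{tiling} with these rhombohedra is therefore a set of edges containing exactly one edge of each cell \cite{LMN,Lammers}.

More generally, an \emph{$N$-fold tiling} assigns integers $X_e\ge0$ to the edges, with sum $N$ around each cell. Its weight in the multinomial model is $\prod_e1/X_e!$, see \cite[Section 2.1]{KP}. A \emph{Gibbs measure} is a measure whose conditional law in any finite region, given the rest, is proportional to this weight. For $N=1$ the conditional laws are uniform. An ergodic Gibbs measure has \emph{frequencies} $p=(p_0,\dots,p_d)$, where $Np_i=\E[X_e]$ for $e$ of type $i$. Note that $\sum p_i=1$. We call $p$ \emph{balanced} if all the $p_i$ are positive and four of them are equal.

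\subsection{Results}

For $N=1$, every ergodic Gibbs measure with balanced frequencies is localized: the height function has exponential tails, with absolute constants (Theorem \ref{every}). For every $N$ and every balanced $p$ there is a localized ergodic Gibbs measure (Theorem \ref{loc}).

It follows that covariances do not decay (Theorem \ref{cov}). In particular the tiling of $\R^3$ of maximal entropy is a mixture of four crystalline states. When $d\ge4$ a balanced $p$ can be irrational, and then the tiling is a \emph{quasicrystal}: its Bragg peaks generate a group of rank $d+1$ (Theorem \ref{bragg}). In $d=3$ the only balanced $p$ is the uniform one, so we do not obtain quasicrystals there.

Theorem \ref{loc} holds for general convex potentials. On $\Z^d$ it gives Sheffield's conjecture at all slopes with three zero coordinates or four equal coordinates. This includes uniform graph homomorphisms $\Z^3\to\Z$ and, by a limit, real Lipschitz functions on $\Z^3$ (Sections \ref{cubic} and \ref{hammock}). We also construct interface states for the Ising model on $\Z^n$, $n\ge4$, at every $\beta>\beta_c$ (Theorem \ref{ising}).

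These results come from one inequality (Theorem \ref{ir}). A reflection positive field on the face-centered cubic lattice, with decaying covariance, has variance at most an absolute constant times the variance of its increments. This is an infrared bound like those of \cite{FSS,FILS}, but it needs no Gaussian domination, and so it applies to hard constraints. The spectral representation on which it rests is classical. Its monotonicity properties, including those in diagonal directions, were used for spin systems by Sokal \cite{Sokal} and by Aizenman and Duminil-Copin \cite[Section 5]{ADC}. What we add is to chain three mirrors until the spectral measure is averaged over the whole torus, and to apply the result to a weakly confined surface.

\section{Combinatorics}

\subsection{Height function}\label{heightsection}

Fix frequencies $p$ with all $p_i>0$. The \emph{height function} of an $N$-fold tiling is defined, up to an additive constant, by
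\be\label{height}
\phi(x+v_i)-\phi(x)=Np_i-X_{(x,x+v_i)}.
\ee
The right side sums to zero around each cell. By comparing two cells which differ in the order of two consecutive steps, it also sums to zero around each parallelogram. These cycles generate all cycles, so $\phi$ is well defined.

When $N=1$ we can lift each $x$ to a point $Y(x)\in\Z^{d+1}$ by
$$Y(x+v_i)-Y(x)=e_i-X_{(x,x+v_i)}\one.$$
The points $Y(x)$ are the vertices of a stepped surface made of unit $d$-cubes, whose projection along $\one$ is the tiling. Up to a constant $\phi(x)=p\cdot Y(x)$, so $\phi$ measures the distance from this surface to a hyperplane with normal $p$.

\subsection{Height models}

We work in the following generality. Let $\Lambda\subset\R^d$ be a lattice with a finite generating set $S=-S$ of nonzero \emph{steps}, and let $\kappa:\Lambda\to\R/\Z$ be a homomorphism. A \emph{field} of \emph{phase} $\theta\in\R/\Z$ is a function $\phi$ on $\Lambda$ with $\phi(x)\in\theta+\kappa(x)+\Z$.

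A \emph{height model} assigns to each step $v$ a convex function
$$W_v:\kappa(v)+\Z\to[0,\infty],\qquad W_{-v}(t)=W_v(-t).$$
We require that $W_v(t)\to\infty$ as $|t|\to\infty$, and that $W_v$ be finite at some positive point and some negative point. By convexity $W_v$ grows at least linearly.

The energy $H_D(\phi)$ of a field in a finite set $D$ is the sum of $W_v(\phi(x+v)-\phi(x))$ over the edges $\{x,x+v\}$ which meet $D$. A field is \emph{admissible} if every edge has finite energy. A \emph{Gibbs field} is a random admissible field whose conditional law in each finite $D$ is proportional to $e^{-H_D}$.

By (\ref{height}), $N$-fold tilings form a height model with
$$\kappa(v_i)=Np_i,\qquad W_{v_i}(Np_i-k)=\log k!\quad(0\le k\le N),$$
and $W_{v_i}=\infty$ elsewhere.

We write $B_R$ for the set of lattice points in the ball of radius $R$, and $\dist$ for the graph distance. Constants $C$ depend only on the model, unless we call them absolute.

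\subsection{Monotonicity}

For two fields of the same phase, convexity of the $W_v$ gives
\be\label{submod}
H_D(\phi\wedge\phi')+H_D(\phi\vee\phi')\le H_D(\phi)+H_D(\phi').
\ee
Let $U:\R\to[0,\infty]$ be convex. For a boundary condition $\xi$, let $\mu_D^\xi$ be the probability measure proportional to
$$w_\xi(\phi)=\exp\Big(-H_D(\phi)-\sum_{x\in D}U(\phi(x))\Big)\,1\{\phi=\xi\text{ off }D\}.$$
The following facts are standard; compare \cite[Chapter 8]{Sheffield}.

\begin{lemma}\label{mono}
(a) Let $t\ge0$. Suppose that $\xi-t$ and $\xi'$ have the same phase and $\xi-t\le\xi'$. Then $\phi-t$ under $\mu_D^\xi$ is stochastically dominated by $\phi$ under $\mu_D^{\xi'}$.

(b) The law of $\phi(0)$ under $\mu_D^\xi$ is log-concave.
\end{lemma}

\begin{proof}
By (\ref{submod}) and the convexity of $U$,
$$w_\xi(\phi+t)\,w_{\xi'}(\phi')\le w_\xi\big((\phi\wedge\phi')+t\big)\,w_{\xi'}(\phi\vee\phi').$$
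This is Holley's criterion, which gives (a). For (b) take $t=1$ and $\xi'=\xi$, and restrict to $\phi(0)=k$ and $\phi'(0)=l$, where $l\le k$. Writing $P_k=\P(\phi(0)=k)$, the four functions theorem \cite{AD} gives $P_{k+1}P_l\le P_{l+1}P_k$.
\end{proof}

\subsection{Clipping}

Fix a phase. For a real function $\eta$ on $\Lambda$, let $\lfloor\eta\rfloor$ be the largest field of this phase which is at most $\eta$. Our assumptions imply that, for some $\delta>0$, each $W_v$ is finite at all points of its domain in $(-1-\delta,1+\delta)$. So $\lfloor\eta\rfloor$ is admissible whenever $\eta$ is $\delta$-Lipschitz.

If in addition $\eta\ge0$ and $\phi$ is admissible, then by (\ref{submod}) the \emph{clipped} field
\be\label{clip}
\big(\phi\vee\lfloor-\eta\rfloor\big)\wedge\lfloor\eta\rfloor
\ee
is admissible. It equals $\phi$ where $\eta\ge|\phi|+1$, and it equals $\lfloor0\rfloor$ where $\eta=0$.

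\subsection{Mirrors}

Let $Q=\{x\in\Z^4:\sum x_i=0\}$ be the face-centered cubic lattice. Its twelve shortest vectors $e_i-e_j$ are its \emph{roots}. The reflection in a root $\alpha$ is
$$r_\alpha x=x-(\alpha\cdot x)\alpha.$$
We say that a height model \emph{has mirrors} if $\R^d$ contains an isometric copy of $Q$ such that, for each root $\alpha$ and step $v$,
\be\label{mirrors}
\alpha\cdot v\in\{0,\pm1\},\qquad r_\alpha v\in S,\qquad W_{r_\alpha v}=W_v.
\ee
The first condition implies that no edge joins the two open sides of the hyperplane $\alpha^\perp$. The last includes equality of the domains, so $\kappa\circ r_\alpha=\kappa$. Some step has $\alpha\cdot v=1$, and then $\alpha=v-r_\alpha v$. Thus each root is a sum of two steps, $Q\subset\Lambda$, and $\kappa$ vanishes on $Q$.

The tiling model has mirrors when $p$ is balanced. If $p_0=p_1=p_2=p_3$, take the roots $v_i-v_j=e_i-e_j$ with $i,j\le3$.

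\section{Mirrors and fluctuations}

Let $(\zeta_x)_{x\in Q}$ be a stationary real random field of finite variance, whose law is invariant under all the $r_\alpha$. Let $G(x)=\Cov(\zeta_0,\zeta_x)$. The field is \emph{reflection positive} if, for each root $\alpha$ and each finitely supported complex function $f$ on $\{x\in Q:\alpha\cdot x\ge0\}$,
\be\label{rp}
\sum_{x,y}\overline{f(x)}f(y)\,G(y-r_\alpha x)\ge0.
\ee

Let $\T=\R^3/2\pi Q^*$ be the dual torus, with Haar probability measure $dq$. Let $\rho$ be the spectral measure of $\zeta$, so that $G(x)=\int e^{iq\cdot x}d\rho(q)$. For a root $\alpha$ put
$$\omega_\alpha(q)=1-\cos(\alpha\cdot q),\qquad\omega=\max_\alpha\omega_\alpha.$$

\begin{thm}\label{ir}
Suppose that $\zeta$ is reflection positive and that $G(x)\to0$ as $|x|\to\infty$. Then for any root $\alpha$,
$$d\rho(q)\le256\,\E[(\zeta_\alpha-\zeta_0)^2]\,\frac{dq}{\omega(q)}.$$
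In particular there is an absolute constant $C_0$ such that
$$\Var(\zeta_0)\le C_0\,\E[(\zeta_\alpha-\zeta_0)^2].$$
\end{thm}

For a function or measure on $\T$, let $A_\alpha$ denote the average of its translates by $u\alpha$, $0\le u\le2\pi$.

\begin{lemma}\label{onestep}
If $\alpha,\beta$ are roots with $\alpha\cdot\beta\ne0$, then $\omega_\alpha\rho\le8A_\alpha(\omega_\beta\rho)$.
\end{lemma}

\begin{proof}
Let $x^\perp$ be the component of $x$ orthogonal to $\alpha$, and multiply $G(x)$ by $\exp(-\eps|\alpha\cdot x|-\eps|x^\perp|^2)$. The product is again a covariance invariant under $r_\alpha$. It still satisfies (\ref{rp}) for this $\alpha$, because the kernel in (\ref{rp}) is multiplied by the positive semidefinite kernel
$$e^{-\eps\alpha\cdot x}\,e^{-\eps\alpha\cdot y}\,e^{-\eps|x^\perp-y^\perp|^2}.$$
Its spectral measure tends weakly to $\rho$ as $\eps\to0$. We will use only the mirror $\alpha$, so we may assume that $G$ is summable. Then $\rho$ has a continuous density $\hat G$.

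Fix $k\perp\alpha$, and for $n\in\Z$ let
$$g(n)=\sum_{\alpha\cdot x=n}G(x)e^{ik\cdot x}.$$
Since $G$ is even and invariant under $r_\alpha$, the sequence $g$ is real and even. Given a finite sequence $a_0,a_1,\dots$, apply (\ref{rp}) to
$$f(x)=a_{\alpha\cdot x}\,e^{ik\cdot x}\,1\{|x^\perp|\le R\}.$$
The layers $\{\alpha\cdot x=n\}$ of $Q$ are translates of one another. Dividing by $R^2$ and letting $R\to\infty$ therefore gives $\sum_{m,n\ge0}\bar a_ma_n\,g(m+n)\ge0$.

By Hamburger's theorem, $g(n)=\int\lambda^{|n|}d\nu(\lambda)$ for a positive measure $\nu$ on $\R$. Since $g$ is summable, $\nu$ is carried by $(-1,1)$, and we can sum under the integral:
$$\hat G(k+t\alpha)=\sum_ng(n)e^{int}=\int\frac{1-\lambda^2}{1-2\lambda\cos t+\lambda^2}\,d\nu(\lambda).$$
The denominator lies between $\sin^2t$ and $4$. Any $q$ can be written as $k+t\alpha$, and then $\omega_\alpha(q)=2\sin^2t$. Hence for every real $u$,
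$$\omega_\alpha(q)\hat G(q)\le2\int(1-\lambda^2)\,d\nu(\lambda)\le8\,\hat G(q+u\alpha).$$
Multiply by $\omega_\beta(q+u\alpha)$ and average over $u\in[0,2\pi]$. This factor has average $1$, because $\alpha\cdot\beta$ is a nonzero integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ir}]
Take $\alpha=e_0-e_1$, $\beta=e_1-e_2$ and $\gamma=e_2-e_3$. Applying the lemma to the pairs $(\alpha,\beta)$, $(\beta,\gamma)$ and $(\gamma,\gamma)$ gives
$$\omega_\alpha\rho\le8A_\alpha(\omega_\beta\rho)\le64A_\alpha A_\beta(\omega_\gamma\rho)\le512A_\alpha A_\beta A_\gamma(\omega_\gamma\rho).$$
The three roots span $\R^3$, so the last measure is a multiple of $dq$. The mass of $\omega_\gamma\rho$ is $\frac12\E[(\zeta_\gamma-\zeta_0)^2]$. The reflections act transitively on the roots, so this mass is the same for all roots, and the bound holds for every $\alpha$.

This proves the first statement away from the zeros of $\omega$. The only zero is $q=0$, and $\rho$ has no atom there because $G\to0$. Near $0$ the function $\omega$ is comparable to $|q|^2$, so $C_0=256\int dq/\omega$ is finite.
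\end{proof}

\section{Localization}

\begin{thm}\label{loc}
Every height model with mirrors has a stationary ergodic Gibbs field $\phi$ such that, for some finite $L$,
$$\E[\phi(0)]=0,\qquad\E[e^{|\phi(0)|/L}]\le2.$$
If all the $W_v$ are infinite outside $[-M,M]$, where $M\ge1$, then $L$ is at most an absolute constant times $M$.
\end{thm}

Here the field itself is stationary under $\Lambda$, not just its gradient. For tilings we can take $M=N$, and (\ref{height}) shows that the frequencies are $p$.

To apply Theorem \ref{ir} we need a state with decaying covariance. We obtain one by confining the surface near the plane $\phi=0$ and taking the highest Gibbs measure. The idea of using extremal solutions in a slab is borrowed from the construction of planelike minimizers \cite{CL}.

\subsection{Confinement}

Let $0<\eps<1$ and $K=\eps^{-2}$. Let $U(t)=\eps|t|$ for $|t|\le K$, and $U(t)=\infty$ otherwise. Fix a phase $\theta$, and take the highest boundary condition $\xi=\lfloor K\rfloor$.

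By Lemma \ref{mono}(a) the measures $\mu_D^\xi$ decrease as $D$ increases. Their limit $\mu_\theta$ is a Gibbs measure of the confined model, and it dominates every other one of phase $\theta$. It is therefore extremal. So it is tail trivial, and the covariances of local functions tend to zero \cite[Chapter 7]{Georgii}. Being the highest measure, it is also invariant under the symmetries of the confined model of phase $\theta$. These include the reflections $r_\alpha$ and the translations by $Q$.

Suppose that $D$ is symmetric under $r_\alpha$, and condition $\mu_D^\xi$ on the values of $\phi$ in $\alpha^\perp$. By (\ref{mirrors}) the two sides become independent, and their laws are mirror images. For a function $F$ of the field in $\{\alpha\cdot x\ge0\}$ we thus have
\be\label{markov}
\E\big[\overline{F(\phi\circ r_\alpha)}F(\phi)\big]=\E\Big[\big|\E[F\mid\phi|_{\alpha^\perp}]\big|^2\Big]\ge0.
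\ee
The inequality passes to the limit $\mu_\theta$. So Theorem \ref{ir} applies to the field $\zeta_x=1\{\phi(x)>k\}$, $x\in Q$, for each $k\in\theta+\Z$.

Let $\phi'$ be an independent copy of $\phi$. Summing the variance bound over $k$ gives
\be\label{width}
\tfrac12\,\E_\theta|\phi(0)-\phi'(0)|\le C_0\,\E_\theta|\phi(\alpha)-\phi(0)|.
\ee

\subsection{Energy}

Translation by $x$ takes $\mu_\theta$ to $\mu_{\theta+\kappa(x)}$. The mixture $\P_\eps=\int_0^1\mu_\theta\,d\theta$ is therefore stationary under all of $\Lambda$.

\begin{lemma}\label{energy}
There is a constant $C$, independent of $\eps$, such that $\E_\eps|\phi(\alpha)-\phi(0)|\le C$ and $\E_\eps|\phi(0)|\le C/\eps$.
\end{lemma}

\begin{proof}
Let $D=B_R$ and $\mathcal H=H_D+\sum_{x\in D}U(\phi(x))$. Given the field outside $D$, the conditional expectation of $e^{\mathcal H/2}$ is
$$\sum e^{-\mathcal H/2}\Big/\sum e^{-\mathcal H},$$
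where the sums are over the values in $D$.

In the numerator, keep only the energy of a spanning forest of $D$ rooted outside $D$. Since $\sum_te^{-W_v(t)/2}<\infty$, the numerator is at most $C^{|D|}$.

In the denominator, keep only the clipped field (\ref{clip}) with
$$\eta(x)=\max\big(0,\,K+1-\delta\,\dist(x,D^c)\big).$$
This field has the given boundary values and lies in $[-K,K]$. It equals $\lfloor0\rfloor$ except within distance $(K+1)/\delta$ of $D^c$. So the denominator is at least $\exp(-C|D|-C_\eps R^{d-1})$.

By Jensen's inequality, $\E_\eps[\mathcal H]\le C|D|+C_\eps R^{d-1}$. Dividing by $|D|$ and letting $R\to\infty$, stationarity gives
$$\sum_{v\in S}\E_\eps\big[W_v(\phi(v)-\phi(0))\big]+\eps\,\E_\eps|\phi(0)|\le C.$$
The lemma follows, since $W_v$ grows at least linearly and $\alpha$ is a sum of two steps.
\end{proof}

\subsection{Removing the confinement}

\begin{proof}[Proof of Theorem \ref{loc}]
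Let $b=1+\sup_\eps\E_\eps|\phi(\alpha)-\phi(0)|$. This is finite by Lemma \ref{energy}, and it is at most $3M$ under the additional hypothesis of the theorem.

For each $\eps$ choose a phase $\theta_0$ with $\E_{\theta_0}|\phi(\alpha)-\phi(0)|\le b$, and let $a_\eps=\E_{\theta_0}[\phi(0)]$. By (\ref{width}),
$$\E_{\theta_0}|\phi(0)-a_\eps|\le2C_0b.$$
The law of $\phi(0)$ is log-concave by Lemma \ref{mono}(b), so it has exponential tails around $a_\eps$ on the scale $b$.

Next, apply Lemma \ref{mono}(a) to the highest boundary conditions of phases $\theta+t$ and $\theta$, with $0\le t<1$. It shows that $\phi-1$ under any $\mu_{\theta'}$ is dominated by $\phi$ under any $\mu_\theta$. The tail bound therefore holds in all phases, with the same center. So the stationary field $\psi=\phi-a_\eps$ satisfies
\be\label{tails}
\E_\eps[e^{|\psi(0)|/L}]\le2,
\ee
where $L$ is an absolute constant times $b$. Along a sequence $\eps\to0$ it converges in law to a stationary admissible field which satisfies (\ref{tails}).

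We check that the limit is a Gibbs field. By Lemma \ref{energy} and (\ref{tails}) we have $|a_\eps|\le C/\eps=o(K)$. The conditional law of $\psi$ in a finite set $D$ is proportional to $e^{-H_D(\psi)}$ times
$$\prod_{x\in D}\exp\big(U(a_\eps)-U(a_\eps+\psi(x))\big).$$
This factor tends to $1$ locally uniformly, and it is at most $\exp(\eps\sum_D|\psi(x)|)$. Since $H_D$ grows at least linearly, the effect of the factor on the conditional law tends to zero in total variation, uniformly over bounded boundary values. So the limit is Gibbs.

The ergodic components of a stationary Gibbs field are Gibbs \cite[Chapter 14]{Georgii}. Choose one which satisfies (\ref{tails}), and subtract its mean. This at most doubles $L$.
\end{proof}

\subsection{All Gibbs measures}

For ordinary tilings we can pass from one Gibbs measure to all of them. The argument is Sheffield's cluster swapping \cite[Chapter 8]{Sheffield}, with the explicit swap found by Lammers \cite{Lammers}.

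\begin{thm}\label{every}
Let $N=1$. Under any ergodic Gibbs measure with balanced frequencies, the height function can almost surely be normalized so that its average over $B_R$ tends to zero. With this normalization $\E[e^{|\phi(0)|/L}]\le2$, where $L$ is an absolute constant.
\end{thm}

Fix a balanced $p$. Call a translation-invariant measure on tilings \emph{flat} if almost surely $\max_{B_R}|\phi-\phi(0)|=o(R)$. An ergodic measure with frequencies $p$ is flat, by the ergodic theorem and the Lipschitz property of $\phi$.

\begin{lemma}\label{entropy}
A flat Gibbs measure has the largest entropy among flat measures.
\end{lemma}

\begin{proof}
Let $\mu$ be flat and Gibbs, let $\nu$ be flat with entropy $h$, and let $\eps>0$. Normalize $\phi(0)=0$. Under either measure, $|\phi|\le\eps R$ on $B_{2R}$ with probability tending to $1$.

Given two such fields, we can clip each to $\lfloor0\rfloor$ across a layer of width $C\eps R$, and then glue them. The result agrees with the first outside $B_R$ and with the second on $B_{(1-C\eps)R}$. So a typical boundary condition for $\mu$ has at least $\exp((h-C\eps-o(1))|B_R|)$ extensions to $B_R$. Under $\mu$ all extensions are equally likely, so $\mu$ has entropy at least $h-C\eps$.
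\end{proof}

Let $h_p$ be this largest entropy. A translation-invariant measure on pairs of tilings with flat marginals has entropy at most $2h_p$. If equality holds then the pair is Gibbs, by the usual argument of Lanford and Ruelle: otherwise, resampling it in a sparse periodic family of finite sets would increase the entropy and preserve flatness.

\begin{proof}[Proof of Theorem \ref{every}]
Let $\phi$ be a height function for the given measure, let $\psi$ be an independent field from Theorem \ref{loc}, and let $g=\phi-\psi$.

\medskip
\noindent\emph{Sheets.} Each cell contains zero or two edges of the symmetric difference of the two tilings. Call two such edges adjacent if they share a cell, and call the connected components \emph{sheets}. Exchanging the tilings along any set of sheets gives another pair of tilings. These are all the pairs with the same superposition.

Exchanging along one sheet changes $\psi$ by a function which jumps by $\pm1$ across that sheet and nowhere else. Within a cell the two jumps join the same two values. As the sheet is connected, the function takes only two values. So each sheet has two sides, and a finite sheet encloses a finite set.

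Call the components of the graph which remain after deleting all sheets \emph{plateaus}. The other edges of a cell join up the ends of its two sheet edges, so each sheet joins exactly two plateaus. It also separates them. The plateaus and sheets are therefore the vertices and edges of a tree. The function $g$ is constant on each plateau and changes by $\pm1$ across each sheet.

\medskip
\noindent\emph{There are at most three infinite sheets.} Exchange the tilings along each sheet independently with probability $1/2$. This does not change the sheets. The new tilings are still flat: $\phi+\psi$ is unchanged, and $g(x)-g(0)$ becomes a sum of at most $\dist(0,x)$ independent signs. The entropy has not decreased, since independent signs maximize the conditional entropy given the superposition. By Lemma \ref{entropy} the new pair has entropy $2h_p$, so it is Gibbs.

Suppose that with positive probability there are four infinite sheets. Then there are five infinite plateaus, and three of them are at even distances from one another in the tree. With positive probability the new $g$ alternates between two values $k-1$ and $k$ on the finite subtree which they span, and equals $k$ on all three. Then $\{g\ge k\}$ has at least three infinite clusters.

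Replace $\phi$ by $\phi\vee\lfloor T-\delta\,\dist(0,\cdot)\rfloor$. By flatness this changes only finitely many values, and for large $T$ it merges the three clusters into one with at least three ends. By the Gibbs property, such a cluster occurs with positive probability. Hence for some $r$, the following event has positive probability: there is a level $k$ and a connected subset of $\{g\ge k\}\cap B_r$ whose removal leaves three infinite components of its cluster.

We count the translates of this event inside $B_R$. For each level $k$ there are $O(R^{d-1})$ of them, by the argument of Burton and Keane \cite{BK}. Only levels attained by $g$ in $B_{2R}$ can occur, and by flatness there are $o(R)$ of these. The total is $o(R^d)$, which contradicts stationarity.

\medskip
\noindent\emph{Finite sheets.} Return to the original independent pair. By the Gibbs property, its law is preserved by exchanging finitely many finite sheets, chosen as a function of the superposition. Each exchange changes $\psi$ by $\pm1$ on the enclosed set. It follows that
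$$\P\big(|\psi(0)|\le T\text{ and at least $n$ finite sheets enclose }0\big)\le C(T+1)/\sqrt n.$$
Letting $n\to\infty$ and then $T\to\infty$, we see that each point is enclosed by finitely many finite sheets.

We can therefore exchange all the finite sheets at once. This turns $\psi$ into a stationary field $\psi^*$, and $\psi^*(0)$ has the same law as $\psi(0)$. The difference $\phi-\psi^*$ jumps only across the infinite sheets. Choose the additive constant in $\phi$ so that this difference has minimum $0$. Then $\phi$ is stationary and $\psi^*\le\phi\le\psi^*+3$.

By the ergodic theorem, the averages of $\phi$ over $B_R$ converge to a conditional expectation of $\phi(0)$. Subtracting this limit gives the theorem, by Jensen's inequality.
\end{proof}

\section{Crystallization}

In this section $p$ is balanced. For $N=1$ we consider any ergodic Gibbs measure with frequencies $p$, and for general $N$ the one given by Theorem \ref{loc}. In both cases $\phi$ is stationary and ergodic, with mean zero and exponential tails.

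\subsection{Covariances}

Recall that $\kappa(\sum n_iv_i)=N\sum n_ip_i$ modulo $1$.

\begin{thm}\label{cov}
Suppose that some $Np_i$ is not an integer. For each $\eps>0$ there is a function $F$ of finitely many tile multiplicities, with $|F|=1$, whose translates $F_x$ satisfy
$$\big|\Cov(F_x,F_0)-e^{2\pi i\kappa(x)}\big|\le\eps\qquad\text{for all }x\in\Lambda.$$
\end{thm}

\begin{proof}
Let $Z_x=e^{2\pi i\phi(x)}$, so that $Z_x=e^{2\pi i\kappa(x)}Z_0$. Since $\kappa\ne0$, stationarity forces $\E[Z_0]=0$. Hence $\Cov(Z_x,Z_0)=e^{2\pi i\kappa(x)}$. Now take
$$F=\exp\Big(\frac{2\pi i}{|B_R|}\sum_{y\in B_R}\big(\phi(0)-\phi(y)\big)\Big).$$
By (\ref{height}) this depends on finitely many $X_e$. By the ergodic theorem it tends to $Z_0$ in $L^2$ as $R\to\infty$.
\end{proof}

So the periodic and quasiperiodic covariances found for $N\to\infty$ in \cite[Section 6]{KP} have counterparts, for these tiles, at finite $N$.

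\subsection{Diffraction}

Let $N=1$, and let $\Pi$ be the orthogonal projection of $\R^{d+1}$ onto $p^\perp$. The image under $\Pi$ of the stepped surface of Section \ref{heightsection} is a tiling with $d+1$ parallelepipeds. Let $\mathcal V_R$ be the set of its vertices in the ball of radius $R$. A wave vector $k\in p^\perp$ is a \emph{Bragg peak} if the amplitude
$$I(k)=\lim_{R\to\infty}\frac1{|\mathcal V_R|}\Big|\sum_{y\in\mathcal V_R}e^{-2\pi ik\cdot y}\Big|$$
exists and is positive. For $m\in\Z^{d+1}$ let $m^\perp=m\cdot p/|p|^2$.

\begin{thm}\label{bragg}
Almost surely, for every $m\in\Z^{d+1}$,
$$I(\Pi m)=\big|\E[e^{2\pi im^\perp\phi(0)}]\big|\ge1-C(m^\perp)^2,$$
where $C$ is absolute. The amplitude vanishes only when $m^\perp$ lies in a discrete subset of $\R$. If some $p_i$ is irrational, the Bragg peaks $\Pi m$ generate a group of rank $d+1$.
\end{thm}

\begin{proof}
Since $m\cdot Y(x)$ is an integer,
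$$e^{-2\pi i\,\Pi m\cdot\Pi Y(x)}=e^{2\pi im^\perp\,p\cdot Y(x)}.$$
This equals $e^{2\pi im^\perp\phi(x)}$ up to a factor of modulus $1$ which does not depend on $x$.

Let $J$ be the projection from $\one^\perp$ to $p^\perp$ along $\one$. Up to a translation,
$$\Pi Y(x)=Jx+\phi(x)\,\Pi\one.$$
By the exponential tails, $\phi(x)=O(\log|x|)$ almost surely. So $\mathcal V_R$ corresponds to the lattice points in the ellipsoid $|Jx|\le R$, up to a vanishing fraction, and the ergodic theorem gives the formula for $I$.

The lower bound follows from $\cos t\ge1-t^2/2$ and Theorem \ref{every}. The characteristic function of $\phi(0)$ is analytic in a strip, so its real zeros are isolated.

If some $p_i$ is irrational then $\Pi$ is injective on $\Z^{d+1}$, and the numbers $m^\perp$ are dense in $\R$. Choose $m_0$ with $0<C(m_0^\perp)^2<1$. Any $m$ differs by a multiple of $m_0$ from a vector $m_1$ with $|m_1^\perp|\le|m_0^\perp|$. Both $\Pi m_0$ and $\Pi m_1$ are Bragg peaks, so the peaks generate $\Pi\Z^{d+1}$.
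\end{proof}

\subsection{Examples}

Take $d=3$ and $N=1$. The entropy is a symmetric and strictly concave function of $p$ \cite{Lammers}, so an ergodic measure of maximal entropy has $p=(\frac14,\frac14,\frac14,\frac14)$. Translation by any $v_j$ multiplies $e^{2\pi i\phi(0)}$ by $i$. By ergodicity this variable takes exactly four values. Conditioning on its value gives four distinct Gibbs measures, each periodic under the face-centered cubic sublattice $Q$.

Take $d=4$ and $p=(a,a,a,a,1-4a)$, with $0<a<\frac14$ irrational. By Theorems \ref{cov} and \ref{bragg}, every ergodic Gibbs measure on tilings with these frequencies is a quasicrystal. Theorem \ref{cov} applies to these frequencies for every $N\ge1$.

\section{Other examples}

\subsection{Height functions on $\Z^d$}\label{cubic}

Let $V:\Z\to[0,\infty]$ be even and convex, with $V(t)\to\infty$. Let $s\in\R^d$ be a slope whose coordinates lie in the interior of the convex hull of $\{V<\infty\}$. For an integer-valued function $h$ with nearest-neighbor potential $V$, the field $\phi(x)=h(x)-s\cdot x$ belongs to the height model with $W_v(t)=V(t+s\cdot v)$.

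The vectors $\pm e_i\pm e_j$ with $1\le i<j\le3$ are the roots of a copy of $Q$, and so are the vectors $e_i-e_j$ with $1\le i\ne j\le4$. The model has mirrors if $s$ is orthogonal to either copy. Theorem \ref{loc} gives the following.

\begin{cor}
If three coordinates of $s$ vanish, or four of them are equal, there is a Gibbs measure under which $h(x)-s\cdot x$ has exponential tails uniformly in $x$.
\end{cor}

Indeed, take $h(x)=\phi(x)+s\cdot x-\theta$, where $\theta\in[0,1)$ is the phase of $\phi$. The corollary covers integer Lipschitz functions, and the solid-on-solid and discrete Gaussian models at every temperature.

Uniform graph homomorphisms $f:\Z^d\to\Z$ correspond to the model with $W_v(\pm\frac12)=0$ and $W_v=\infty$ elsewhere, through $f=2(\phi-\theta)$. For every $d\ge3$ we get a Gibbs measure for $f$ which is invariant under even translations and has exponential tails. No such measure exists for $d=2$ \cite{CPST}.

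\subsection{The hammock potential}\label{hammock}

Brascamp, Lieb and Lebowitz \cite{BLL} asked whether real-valued random Lipschitz functions are localized for $d\ge3$. We obtain the infinite-volume form of this statement.

\begin{cor}
For $d\ge3$ there is a stationary field $\phi:\Z^d\to\R$ with exponential tails whose conditional law in each finite set is normalized Lebesgue measure on the $1$-Lipschitz extensions.
\end{cor}

\begin{proof}
Let $\phi_M$ be the field of Theorem \ref{loc} for integer $M$-Lipschitz functions. The fields $\phi_M/M$ have uniformly exponential tails. Let $\phi$ be a subsequential limit.

Given the other values, $\phi(x)$ is uniform on the interval
$$\big[\max_{y\sim x}\phi(y)-1,\ \min_{y\sim x}\phi(y)+1\big],$$
which may be a single point. So almost surely, if $\phi(x)=\phi(y)+1$ for a neighbor $y$, then this interval is a point, and $x$ has a neighbor $z$ with $\phi(z)=\phi(x)+1$. Repeating the argument gives a path along which $\phi$ grows linearly. This contradicts $\phi(x)=O(\log|x|)$.

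Thus all the Lipschitz inequalities are strict, and the polytope of extensions to any finite set has nonempty interior. At such boundary values the discrete uniform measures converge to normalized Lebesgue measure.
\end{proof}

\subsection{Ising interfaces}

A stepped surface is an interface of the Ising model on $\Z^{d+1}$ at zero temperature. At positive temperature, interface states on $\Z^n$ normal to an axis were constructed by Dobrushin \cite{Dobrushin} for $n\ge3$ and large $\beta$. Van Beijeren's argument \cite{vB} reaches the critical temperature of $\Z^{n-1}$. For $n\ge4$, Theorem \ref{ir} gives the whole range of phase coexistence.

Let $\mu^\pm$ be the plus and minus states. We use two known facts. The Gibbs state in a constant nonzero field is unique, and its magnetization has the sign of the field. In zero field and for $\beta>\beta_c$, every translation-invariant Gibbs state is a mixture of $\mu^+$ and $\mu^-$ \cite{Bodineau}. We write $\mu^y$ for the law of $\sigma(\cdot+y)$ under $\mu$.

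\begin{thm}\label{ising}
Let $n\ge4$ and $\beta>\beta_c(\Z^n)$. Let $p\in\R^n$ be nonzero, with three zero coordinates or four equal coordinates. There is a zero-field Gibbs state $\mu$ such that $\mu^y\to\mu^\pm$ as $p\cdot y\to\pm\infty$.
\end{thm}

\begin{proof}
Choose a copy of $Q$ orthogonal to $p$, as in Section \ref{cubic}. Let $\mu_\eps$ be the plus state in the external field $\eps\tanh(p\cdot x)$. Then $\mu_\eps^y$ is the plus state in a translated field, so it is a stochastically increasing function of $p\cdot y$.

Each $\mu_\eps^y$ is extremal, is invariant under $Q$ and its reflections, and satisfies (\ref{markov}). By Theorem \ref{ir}, the spectral density of the spins on $Q$ is at most $1024/\omega$. This bound is integrable, so
\be\label{block}
\Var\Big(\frac1{|Q\cap B_R|}\sum_{x\in Q\cap B_R}\sigma(x)\Big)\to0\qquad\text{as }R\to\infty,
\ee
uniformly in $\eps$ and $y$.

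As $p\cdot y\to\pm\infty$, the state $\mu_\eps^y$ tends to the Gibbs state in the constant field $\pm\eps$. So the mean spin under $\mu_\eps$ is at most $0$ at some point $y_\eps$ and at least $0$ at one of its neighbors. Let $\mu$ be a subsequential limit of $\mu_\eps^{y_\eps}$ as $\eps\to0$. It is a zero-field Gibbs state, and $\mu^y$ is again increasing in $p\cdot y$.

The limits of $\mu^y$ as $p\cdot y\to\pm\infty$ therefore exist, and they are translation-invariant Gibbs states. They satisfy (\ref{block}), which fails for any proper mixture of $\mu^+$ and $\mu^-$. So each limit is $\mu^+$ or $\mu^-$. By the choice of $y_\eps$, the upper limit has nonnegative magnetization and the lower limit has nonpositive magnetization.
\end{proof}

For $n=4$ this gives interfaces normal to $(0,0,0,1)$ and to $(1,1,1,1)$. For $n\ge5$ it includes interfaces with irrational normals.

\section{Further directions}

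The main limitation of the method is its need for three independent mirrors. Here are some questions which it leaves open.

\begin{enumerate}
\item Is the tiling of $\R^3$ with frequencies $(a,a,a,1-3a)$ a quasicrystal for irrational $a$? There are only two independent mirrors, and the integral which replaces $C_0$ diverges logarithmically.

\item Do covariances decay exponentially within each of the four crystalline states in $\R^3$?

\item In the quasicrystals of Theorem \ref{bragg}, does the rescaled height function converge to a Gaussian free field?

\item Icosahedral tilings have a height function with three components, and neither monotonicity nor reflection positivity is available for them. Are they localized?
\end{enumerate}

\end{document}
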